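# DHR representations of conformal nets and sharp energy bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamo, Giorgetti and Tanimoto showed that a DHR representation of a conformal net induces positive-energy representations of the Virasoro group and of loop groups. We extend this from the stress tensor and the currents to all fields, with optimal energy bounds that are uniform in the representation. We also prove the converse: every positive-energy representation of the fields satisfying these bounds comes from a DHR representation. For finitely strongly generated unitary vertex operator algebras the bounds are automatic. All such algebras are therefore strongly local, and all their unitary modules integrate to DHR representations.

## 1. Introduction

### Previous results

Let $\mathcal A$ be a diffeomorphism covariant conformal net and $\rho$ a DHR representation. By [AGT, Theorems 4.2 and 5.1], $\rho$ induces a positive-energy representation of the Virasoro group, and of $\tilde LG$ if $\mathcal A$ contains a loop group net. These representations agree with $\rho$ on localized elements. See also [DFK, W1, H, G1]. To our knowledge, the best further results are the following.

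* Henriques and Tener [HT1, HT2] attach a unitary vertex operator algebra (VOA) $V$ to every $\mathcal A$. This proves [CKLW, Conjecture 9.4] in a weakened form, without polynomial energy bounds. They turn $\rho$ into a $V$-module if its conformal Hamiltonian has discrete spectrum and finite-dimensional eigenspaces. A characterization of the resulting VOAs by a different boundedness condition is announced in [HT1] and is the subject of [HT3].
* The passage from modules to DHR representations is known for particular families. These include the Virasoro algebras [W2], and affine, lattice and related rational models with their cosets and extensions [T, G2].
* Every simple unitary VOA is conjectured to be *strongly local*: its fields satisfy polynomial energy bounds and generate a local net [CKLW, Conjecture 8.18]. Carpi, Tanimoto and Weiner [CTW] deduce strong locality from energy bounds of order $d-1$ for primary fields of weight $d\ge2$. They show that no lower order is possible, and they verify the bounds for $\mathcal W_3$. For other examples see [CKLW, CG, G2].

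### Definitions

Hilbert spaces are separable, $S^1=\mathbb R/2\pi\mathbb Z$, and $z=e^{i\theta}$. Let $V=\bigoplus V_d$ be a simple unitary VOA with vacuum $\Omega$, conformal vector $\nu$, central charge $c$ and completion $H$. For $v\in V_d$ write $Y(v,z)=\sum v_nz^{-n-d}$, and extend $v\mapsto v_n$ linearly. Define $v^*$ by $(v_n)^*=(v^*)_{-n}$, and call $v$ *Hermitian* if $v=v^*$.

A **positive-energy representation** of $V$ consists of a Hilbert space $K$, a self-adjoint operator $L\ge0$ with spectral projections $P_E=1_{[0,E]}(L)$, and a weak $V$-module structure on $K^b=\bigcup_EP_EK$ such that
$$\nu_0=L,\qquad \langle\eta,v_n\xi\rangle=\langle (v^*)_{-n}\eta,\xi\rangle,\qquad e^{i\theta L}v_ne^{-i\theta L}=e^{-in\theta}v_n .$$
Continuous spectrum and infinite multiplicities are allowed. The completion of any unitary module is an example. Morphisms are bounded operators intertwining $e^{i\theta L}$ and all modes.

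The representation is **energy-bounded** if each $\|v_nP_E\|$ is polynomially bounded in $n$ and $E$. We then put $Y(v,f)=\sum\hat f_nv_n$ on $K^\infty=\bigcap_k\operatorname{Dom}L^k$, for $f\in C^\infty(S^1)$. It is **sharp** if for every $v\in V_d$, $d\ge1$, there are $C,k$ with
$$\|v_nP_E\|\le C(1+|n|)^k\,E^{\max(d-1,\,1/2)}\qquad(n\in\mathbb Z,\ E\ge1).\tag{1}$$

### New results

**Theorem A.** *Let $\mathcal A$ be any conformal net, $V$ its VOA, and $\rho$ any DHR representation on $K$. Then $K$ carries a sharp positive-energy representation $Y^\rho$ of $V$ such that*
$$\overline{Y^\rho(v,f)}=\rho_I\big(\overline{Y(v,f)}\big)\qquad(v\in V,\ \operatorname{supp}f\subset I).\tag{2}$$
*The constants in (1) do not depend on $\rho$. In particular, every conformal net comes from a strongly local VOA.*

For the stress tensor and the currents, (2) is the infinitesimal form of the theorem of [AGT]. We use the stress tensor case as an input.

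**Theorem B.** *A simple unitary VOA $V$ is the VOA of a conformal net $\mathcal A$ if and only if its vacuum representation is sharp. In that case $\rho\mapsto Y^\rho$ is an isomorphism from the category of DHR representations of $\mathcal A$ onto the category of sharp positive-energy representations of $V$.*

The "if" in the first sentence is due to [CTW].

**Theorem C.** *If a simple unitary VOA $V$ is finitely strongly generated, then all its positive-energy representations are sharp. Hence $V$ is strongly local, and the DHR representations of its net are exactly the positive-energy representations of $V$.*

Theorem C covers all simple unitary $C_2$-cofinite VOAs, by [GN]. It also covers all simple unitary $\mathcal W$-algebras that are VOAs, rational or not, such as the principal $\mathcal W$-algebras of simple Lie algebras shown to be unitary in [KMP]. We do not settle the strong locality conjecture without finite strong generation.

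## 2. Tools

In estimates we always take $E\ge1$, and constants do not depend on $E$. Put $\alpha_\theta=\operatorname{Ad}e^{i\theta L}$.

An operator $B$ on $K^b$ has *degree $n$* if it has an adjoint on $K^b$ and $\alpha_\theta(B)=e^{-in\theta}B$. Then $BP_E=P_{E-n}B$ is bounded, by the closed graph theorem, and $\|B^*P_E\|=\|BP_{E+n}\|$. Since $B^*B$ commutes with $L$, a bound $\|BP_E\|\le AE^p$ is equivalent, up to a factor $2^p$, to $\|B(1+L)^{-p}\|\le A$.

### Quoted facts

**(F1)** [CKLW] The space $V$ is spanned by the vectors $L_{-1}^ju$ with $u$ Hermitian quasi-primary. As a vertex algebra it is generated by $\nu$ and the Hermitian primary vectors. For $v\in V_d$,
$$(L_{-1}v)_n=-(n+d)v_n,\qquad [v_m,w_n]=\sum_{j\ge0}\binom{m+d-1}{j}(v_{(j)}w)_{m+n}.$$
The second formula shows that $\|v_n\eta\|$ is polynomially bounded in $n$ for fixed $v,\eta\in V$.

In an energy-bounded representation, $Y(v,f)\xi\in K^\infty$ depends continuously on $f$ and on $\xi\in K^\infty$. Fields with disjoint supports commute on $K^\infty$.

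**(F2)** [TL, FH] Consider a positive-energy unitary representation of the Virasoro algebra, and put $T(f)=\sum\hat f_nL_n$. Then $\|L_nP_E\|\le C(1+|n|)^{3/2}E$. For real $f$, the operator $T(f)$ is essentially self-adjoint on $K^\infty$, and $e^{isT(f)}$ acts continuously on $K^\infty$. The same holds for smeared Hermitian fields of weight one.

The $e^{iT(f)}$ generate a projective representation $U$ of the universal cover of $\mathrm{Diff}_+(S^1)$. With $\gamma_*f=(\gamma'f)\circ\gamma^{-1}$, the operator $U(\gamma)T(f)U(\gamma)^*$ equals $T(\gamma_*f)$ plus the usual Schwarzian scalar. Consequently $(1+L)^pU(\gamma)(1+L)^{-p}$ is bounded, locally uniformly in $p\ge0$. All these scalars and bounds depend on the representation only through $c$.

For $f>0$ put $t(f)=2\pi/\int f^{-1}d\theta$, and choose $\gamma$ with $\gamma_*1=f/t(f)$. The Schwarzian formula reads
$$t(f)\,U(\gamma)LU(\gamma)^*=T(f)+r(f),\qquad r(f)=\frac c{48\pi}\int\frac{f'^2}{f}\,d\theta-\frac c{24}\big(\hat f_0-t(f)\big).\tag{3}$$
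Since $f'^2\le2f\|f''\|_\infty$, we have $|r(f)|\le C\|f\|_{C^2}$.

In an energy-bounded representation of $V$, a primary $v\in V_d$ satisfies
$$U(\gamma)Y(v,f)U(\gamma)^*=Y\big(v,(\gamma'^{\,d-1}f)\circ\gamma^{-1}\big).$$
For Möbius $\gamma$ it suffices that $v$ be quasi-primary. The proof in [CKLW, §6] uses only the commutation relations and the energy bounds.

**(F3)** [AGT, NS] A DHR representation $\rho$ carries a Virasoro representation as in (F2), with the central charge of $\mathcal A$. It satisfies $e^{iT^\rho(f)}=\rho_I(e^{iT(f)})$ for real $f$ supported in $I$, and $\rho$ is covariant under $U^\rho$. In particular $e^{2\pi iL}$ commutes with $\rho(\mathcal A)$.

**(F4)** [HT1, Theorems A and B], [HT2, Theorem B] The finite-energy vectors of a conformal net form a unitary VOA $V$ with $\dim V_d<\infty$, whose Virasoro field is that of the net. The closed smeared fields supported in $I$ generate $\mathcal A(I)$. If $V$ is strongly local, the VOA of its net is $V$.

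**(F5)** [HT2, Theorem A and Appendix A] For the VOA of a conformal net, disjoint embeddings of discs give bounded operators compatible with point insertions. We need one case: the map $a\otimes b\mapsto Y(5^{-L_0}a,\tfrac12)5^{-L_0}b$ is bounded from $H\otimes H$ to $H$. By homogeneity this gives, on $H$,
$$\|P_EY(v,1)P_E\|\le C\,3^d9^E\|v\|\qquad(v\in V_d),\tag{4}$$
with $C$ independent of $d$ and $v$.

### Five lemmas

The first is a version of Buchholz's lemma [B].

**Lemma 1.** *If $B_1,\dots,B_k$ have degrees at least $m\ge1$, then*
$$\Big\|\sum_iB_i^*B_iP_E\Big\|\le\frac Em\,\Big\|\big(P_{E-m}[B_i,B_j^*]P_{E-m}\big)_{i,j}\Big\|.$$

*Proof.* Let $a(E)$ be the left side and $b(E)$ the matrix norm on the right. The column operator $(B_iP_E)_i$ has squared norm $a(E)$ and range in $(P_{E-m}K)^k$. For $\xi_i\in P_{E-m}K$,
$$\Big\|\sum_jB_j^*\xi_j\Big\|^2=\sum_{i,j}\langle\xi_i,[B_i,B_j^*]\xi_j\rangle+\sum_{i,j}\langle B_j\xi_i,B_i\xi_j\rangle .$$
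The last sum is at most $\sum_{i,j}\|B_j\xi_i\|^2\le a(E-m)\sum\|\xi_i\|^2$. Thus $a(E)\le b(E)+a(E-m)$. Iterate, using that $b$ is nondecreasing and that $a$ vanishes below $m$. ∎

Let $u\in V_d$ be Hermitian quasi-primary, $d\ge1$. Skew-symmetry gives $u_{(0)}u\in L_{-1}V_{2d-2}$. So by (F1) there is a finite sum
$$[u_n,u_{-n'}]=\sum_\iota q_\iota(n,n')\,w^\iota_{n-n'},\qquad w^\iota\in V_{D_\iota},\quad D_\iota\le2d-2,\tag{5}$$
where $q_\iota$ is a polynomial of degree at most $2d-1-D_\iota$.

**Lemma 2.** *Let $K$ be energy-bounded.*

*(a) If $b\ge0$ and $\|w_0^\iota P_E\|\le AE^b$ for all $\iota$ and $E$, then $\|u_nP_E\|\le CA^{1/2}(1+|n|)^kE^{(b+1)/2}$ for all $n$. Here $C,k$ depend only on $V$, $u$ and an upper bound for $b$.*

*(b) If $\|w_0P_E\|\le C_wE^{D-1}$ for all even $D\ge2$ and all $w\in V_{\le D}$, then $K$ is sharp.*

*Proof.* (a) For $n>0$ use Lemma 1 and (5). For $n<0$ take adjoints. For $n=0$, let $\gamma$ be a nontrivial Möbius dilation fixing $0$ and $\pi$. Then $U(\gamma)u_1U(\gamma)^*=Y(u,f)$ with
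$$\hat f_0=\frac1{2\pi}\int\gamma'(\theta)^de^{i\theta}d\theta .$$
This is nonzero, because $\gamma'$ is even and strictly monotone on $(0,\pi)$. By (F2), $\|Y(u,f)(1+L)^{-(b+1)/2}\|\le CA^{1/2}$. Averaging over rotations gives the same bound for $\hat f_0u_0$.

(b) Apply (a) with $b=2d-3$ if $d\ge2$, and with $b=0$ if $d=1$. Then use (F1). ∎

**Lemma 3** (cf. [CKLW, §7]). *Let $\mathcal D_0$ be a dense subspace of $K$. A subspace $\mathcal D\subset K^\infty$ that contains $e^{itL}\mathcal D_0$ for $|t|<\varepsilon$ is dense in $K^\infty$.*

*Proof.* For $g\in C_c^\infty(-\varepsilon,\varepsilon)$, the operator $\int g(t)e^{itL}dt$ is continuous from $K$ to $K^\infty$. It maps $\mathcal D_0$, and hence $K$, into the $K^\infty$-closure of $\mathcal D$. Let $g$ run through an approximate identity. ∎

**Lemma 4.** *Let $\phi^i(z)=\sum\phi^i_mz^{-m-d_i}$, $1\le i\le n$, where $\phi^i_m$ has degree $m$ and $\|\phi^i_mP_E\|$ is polynomially bounded. Suppose these fields are pairwise local of order $N$, and put*
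$$X(z)=\prod_{i<j}(z_i-z_j)^N\,\phi^1(z_1)\cdots\phi^n(z_n).$$
*Then $\langle\eta,X(z)\xi\rangle\in C^\infty((S^1)^n)$, and it depends continuously on $\xi,\eta\in K^\infty$. If $\phi^i=Y(v^i,\cdot)$ in a representation of $V$, its Taylor series in $w_i=z_i-z_0$ is*
$$\Big\langle\eta,\;Y\Big(\prod_{i<j}(w_i-w_j)^N\,Y(v^1,w_1)\cdots Y(v^n,w_n)\Omega,\ z_0\Big)\xi\Big\rangle.\tag{6}$$

*Proof.* In $X$, each field can be moved to either end. So $P_EX(z)P_E$ is a Laurent polynomial with exponents $O(E)$, and its coefficients are polynomially bounded in $E$. Decomposing $\xi,\eta$ dyadically in energy proves the first claim. On $K^b$, formula (6) is the associativity of modules [LL]. It extends by continuity. ∎

Now let $\mathcal B(I)$ be an isotone family of von Neumann algebras on $K$, covariant under $U$. Assume that $\operatorname{Ad}U(\gamma)$ is trivial on $\mathcal B(I)$ whenever $\gamma$ fixes $I\subset S^1$ pointwise. Put
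$$J_s=(-s,s),\qquad M_m(x)=\int_0^{2\pi}e^{im\theta}\alpha_\theta(x)\frac{d\theta}{2\pi},\qquad\|B\|_L=\|B(1+L)^{-1}\|.$$
For local $x$, the operator $M_m(x)$ has degree $m$. Let $\beta:\mathcal B(J_1)\to\mathcal B(J_{1/2})$ be induced by any diffeomorphism equal to $\theta\mapsto\theta/2$ on $J_1$.

**Lemma 5.** *There is a rapidly decreasing sequence $(a_m)$, depending only on $c$, such that*
$$\|M_0(x-\beta x)\|_L\le\sum_{m\ne0}a_m\|M_m(x)\|_L\qquad(x\in\mathcal B(J_{1/2})).$$

*Proof.* Choose $g$ supported in $J_{1/2}$ with $\hat g_0=1$, and put $h=g-g(\cdot-\pi)$. Then
$$B=\int h(\theta)\alpha_\theta(x)\frac{d\theta}{2\pi}=\sum_{m\ne0}\hat h_mM_m(x).$$
Choose $\gamma$ with $\gamma(\theta)=\theta$ and $\gamma(\pi+\theta)=\pi+\theta/2$ for $|\theta|\le1$. Then
$$U(\gamma)BU(\gamma)^*=\int g(\theta)\big(\alpha_\theta(x)-\alpha_{\pi+\theta/2}(\beta x)\big)\frac{d\theta}{2\pi}.$$
The rotation average of this operator is $M_0(x-\beta x)$. Averaging contracts $\|\cdot\|_L$, and $\operatorname{Ad}U(\gamma)$ is bounded for this norm by (F2). ∎

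## 3. Proof of Theorem A

We obtain the fields as Taylor coefficients of shrinking bounded observables, refining the scaling limits of [FJ]. No constant in this section depends on $\rho$.

### Step 1. An expansion in the vacuum

Let $\omega$ be the vacuum state and $I_0=(-\pi/2,\pi/2)$. Let $\delta_\lambda$ be the Möbius map that multiplies $\tan(\theta/2)$ by $\lambda>0$.

We use the Bisognano–Wichmann theorem [GF]. The modular conjugation $\Theta$ of $\mathcal A((0,\pi))$ implements $\theta\mapsto-\theta$. The modular operator of $\mathcal A(I_0)$ is $\Delta=e^{-\pi(L_1+L_{-1})}$, and its modular conjugation is $\Theta(-1)^{L_0}$.

Put $\tau(x)=\Theta x^*\Theta$. For $x\in\mathcal A(I_0)$ and $\lambda>0$ define
$$x_\lambda=U(\delta_\lambda)xU(\delta_\lambda)^*,\qquad x_{-\lambda}=\tau(x_\lambda),\qquad x_0=\omega(x)1.$$
Then
$$\Delta^{1/4}x_\lambda\Omega=\lambda^{L_0}\Delta^{1/4}x\Omega\qquad(-1\le\lambda\le1).\tag{7}$$
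For $\lambda>0$ this is the identity of [BDL, §3]. The case $\lambda<0$ follows from $\tau(x)\Omega=(-1)^{L_0}\Delta^{1/2}x\Omega$ and $(-1)^{L_0}\Delta(-1)^{L_0}=\Delta^{-1}$.

Let $x^{(d)}$ be the component of $\Delta^{1/4}x\Omega$ in $V_d$. Then $\|x^{(d)}\|\le\|x\|$ and $(\tau x)^{(d)}=(-1)^dx^{(d)}$. Every vector of $V_d$ has the form $x^{(d)}$, because $\Delta^{1/4}\mathcal A(I_0)\Omega$ is dense and $\dim V_d<\infty$.

Let $R=2^{L_0}e^{L_1}$, a bijection of each $V_{\le d}$. Since $\|L_1|_{V_j}\|\le j$, estimate (4) gives
$$\|P_EY(Rx^{(d)},1)P_E\|\le C\,9^{d+E}\|x\|.\tag{8}$$
We claim that, with $\lambda_0=10^{-3}$,
$$\langle\eta,x_\lambda\xi\rangle=\sum_{d\ge0}\lambda^d\langle\eta,Y(Rx^{(d)},1)\xi\rangle\qquad(\xi,\eta\in V,\ -\lambda_0\le\lambda\le\lambda_0).\tag{9}$$

First let $\xi=\Omega$. For $0\le t<\pi/4$, the Gauss decomposition in $SL_2$ gives
$$\eta_t:=\Delta^{-t/\pi}\eta=e^{(\tan t)L_{-1}}(\cos t)^{-2L_0}e^{(\tan t)L_1}\eta .$$
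By (7), $\langle\eta,\Delta^{1/4-t/\pi}x_\lambda\Omega\rangle=\sum\lambda^d\langle\eta_t,x^{(d)}\rangle$. The $V_d$-component of $\eta_t$ is polynomially bounded in $d$, uniformly in $t$. Let $t\uparrow\pi/4$ and use $Y(w,1)\Omega=e^{L_{-1}}w$ to obtain (9) for $\xi=\Omega$.

Now let $\xi,\eta$ be homogeneous. Define
$$F(z)=\langle\eta,x_\lambda Y(\xi,z)\Omega\rangle\quad(|z|<1),\qquad F(z)=\sum_nz^{-n-\operatorname{wt}\xi}\langle(\xi_n)^*\eta,x_\lambda\Omega\rangle\quad(|z|>1).$$
Both series have polynomially bounded coefficients. By (F4) and locality, their distributional boundary values agree off the arc $\overline{I_0}$. So $F$ extends holomorphically to $\mathbb C\setminus\overline{I_0}$.

Let $F_d$ be the rational function obtained by replacing $x_\lambda$ with $Y(Rx^{(d)},1)$. Then $(z-1)^{d+\operatorname{wt}\xi}F_d$ is a polynomial of degree at most $d+\operatorname{wt}\eta$. By (8), $|F_d|\le C_{x,\xi,\eta}9^d$ on $|z|\le1/10$. The maximum of a polynomial of degree $k$ on $|z|\le3$ is at most $30^k$ times its maximum on $|z|\le1/10$. Hence $|F_d|\le C'_{x,\xi,\eta}600^d$ on $O=\{|z|<3,\ |z-1|>1/2\}$.

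So $\sum\lambda^dF_d$ converges uniformly on $O$. By the case $\xi=\Omega$, it has the same Laurent coefficients as $F$ on $2<|z|<3$. Since $O\setminus\overline{I_0}$ is connected, the two functions agree at $0$. This proves (9).

### Step 2. Exponential type

We use the following form of the two-constants theorem.

**(TC)** Let $F$ be holomorphic near a closed upper or lower half-disc of radius $r$ centred at $0$. If $\|F\|\le M$ on the diameter and $\|F\|\le Me^S$ on the arc, with $S\ge0$, then $\|F(\lambda)\|\le Me^{4S|\lambda|/(\pi r)}$.

Indeed, the harmonic measure of the arc is at most $4|\lambda|/(\pi r)$.

By (8) and (9), $P_Ex_\lambda P_E$ extends holomorphically to $|\lambda|\le\lambda_0$, with norm at most $C9^E\|x\|$. For real $\lambda$ of either sign its norm is at most $\|x\|$. So (TC) bounds the extension by
$$\|x\|\,e^{\kappa E|\lambda|}\qquad(|\lambda|\le\lambda_0).\tag{10}$$
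Below, the constant $\kappa$ may increase from line to line.

### Step 3. A local energy cutoff

Let $h_t=\cos^2(\theta/2)+t^2\sin^2(\theta/2)$. For $0<t\le1$ we have $T(h_t)=tU(\delta_t)^*L_0U(\delta_t)$. Let $P^t_S$ be its spectral projection for $[0,S]$, where $S\ge1$. Then
$$P_S^tx_\lambda P_S^t=U(\delta_t)^*P_{S/t}\,x_{t\lambda}\,P_{S/t}U(\delta_t).$$
By (10), this extends to $|\lambda|\le\lambda_0/t$ with the bound $\|x\|e^{\kappa S|\lambda|}$, which does not depend on $t$.

Fix a smooth $0\le\chi\le1$, supported in $J_3$ and equal to $1$ on $I_0$. Put $f_t=\chi h_t+\varepsilon_t(1-\chi)$, where $\varepsilon_t>0$ is chosen by the intermediate value theorem so that $\int f_t^{-1}=\int h_t^{-1}=2\pi/t$. Then $\min f_t\le t$. Hence, as $t\to0$, we have $\varepsilon_t\to0$ and $f_t\to f_0:=\chi h_0$ in $C^\infty$.

The vector fields $h_t$ and $f_t$ have the same period and agree on $I_0$. So some diffeomorphism $\gamma_t$ fixes $I_0$ pointwise and satisfies $\gamma_{t*}h_t=f_t$. Its implementer commutes with $\mathcal A(I_0)$. By (3) it conjugates $T(h_t)$ to $T(f_t)+r(f_t)$, and $r(f_t)$ stays bounded as $t\to0$.

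Let $Q_S=1_{(-\infty,S]}(T(f_0))\in\mathcal A(J_3)$. Choose a continuous $\psi$ with $1_{(-\infty,S]}\le\psi\le1_{(-\infty,S+1]}$. By the above, for small $t$ the function
$$Q_S\,\psi(T(f_t))\,x_\lambda\,\psi(T(f_t))\,Q_S$$
extends from $[-1,1]$ to $|\lambda|<\lambda_0/t$, with bound $\|x\|e^{\kappa S|\lambda|}$. Its $d$-th Taylor coefficient is a linear function of $x^{(d)}$.

We have $T(f_t)\to T(f_0)$ on a common core, hence in the strong resolvent sense. So these functions converge strongly to $Q_Sx_\lambda Q_S$ on $[-1,1]$. By Vitali's theorem, $Q_Sx_\lambda Q_S$ extends to an entire function $G_S$ with
$$\|G_S(\lambda)\|\le\|x\|e^{\kappa S|\lambda|}.$$
Its $d$-th coefficient is again a linear function of $x^{(d)}$. By analytic continuation, $G_S$ takes values in $\mathcal A(J_3)$. We can therefore apply $\rho$ to it.

### Step 4. The fields in $\rho$

From now on $L$ and $P_E$ refer to $\rho$. We first show that there is $b\ge1$ such that, for every $N$,
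$$\|(1-\rho(Q_{bE}))P_E\|\le C_NE^{-N}.\tag{11}$$
Let $T=T^\rho(f_0)$, and let $T'$ be the sum of its modes with $|n|\le\sqrt E$. By (F2), $\|T'P_{2E}\|\le bE/2$ for a suitable $b$, and $\|(T-T')P_{2E}\|\le C_NE^{-N}$. By (F3), $Q^\perp=1-\rho(Q_{bE})$ is the spectral projection of $T$ for $(bE,\infty)$. So for $E'\le2E$,
$$\|Q^\perp P_{E'}\|\le(bE)^{-1}\|Q^\perp TP_{E'}\|\le\tfrac12\|Q^\perp P_{E'+\sqrt E}\|+C_NE^{-N}.$$
Iterating $\lfloor\sqrt E\rfloor$ times proves (11).

Put $\Gamma_j(\lambda)=P_E\,\rho(G_{2^jbE}(\lambda))\,P_E$ for $j\ge0$. On $[-1,1]$ these functions converge to $P_E\rho(x_\lambda)P_E$. Since $G_S=Q_SG_{2S}Q_S$, estimate (11) gives
$$\|\Gamma_{j+1}(\lambda)-\Gamma_j(\lambda)\|\le C_N(2^jE)^{-N}\|x\|\,e^{\kappa2^jE|\lambda|}.\tag{12}$$
On $[-1,1]$ the exponential factor can be omitted.

Suppose an entire function is bounded by $Me^{S|\lambda|}$ everywhere and by $M$ on $[-1,1]$. By Cauchy's estimates its $d$-th coefficient is at most $eMS^d$. Its Taylor remainder of order $n$ on $[-1,1]$ is at most $C_nM(S|\lambda|)^n$, as one sees by treating $S|\lambda|\le\frac12$ and $S|\lambda|>\frac12$ separately.

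Apply this to $\Gamma_0$ and to the differences (12), with $N$ large, and sum. We obtain sesquilinear forms $\Phi_d(x)$ on $K^b$, linear in $x^{(d)}$, such that $\|P_E\Phi_d(x)P_E\|\le C_dE^d\|x\|$ and
$$\Big\|P_E\Big(\rho(x_\lambda)-\sum_{d<n}\lambda^d\Phi_d(x)\Big)P_E\Big\|\le C_n(|\lambda|E)^n\|x\|\qquad(-1\le\lambda\le1).\tag{13}$$
The definitions for different $E$ are compatible, by uniqueness of Taylor coefficients.

Define a linear map $\Phi^\rho$ on $V$ by $\Phi^\rho(Rx^{(d)})=\Phi_d(x)$. Then $\Phi^\rho(\Omega)=1$. In the vacuum representation $\Phi(v)=Y(v,1)$, by (9). The forms $\Phi^\rho(v)$ commute with $e^{2\pi iL}$. Hence $v_n^\rho:=M_n(\Phi^\rho(v))$ is an operator of degree $n$, and
$$\|v_n^\rho P_E\|\le C_v(E+|n|)^d\qquad(v\in V_{\le d}).\tag{14}$$
Let $Y^\rho$ have these modes. The vacuum case of (14) shows that $V$ is energy-bounded.

### Step 5. The module axioms and (2)

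Fix an interval $I$. The local algebras are type III factors, so there is a unitary $W_1:H\to K$ implementing $\rho$ on an interval containing $\overline I$. For smooth $g$ supported in a small fixed neighbourhood of $0$, put
$$W=W_g=\int g(t)\,e^{itL}W_1e^{-itL_0}\,dt .$$
Both $W$ and $W^*$ intertwine the actions of $\mathcal A(I)$ and preserve smooth vectors. Along an approximate identity, $W_g\to W_1$ strongly. By Lemma 3, the span $\mathcal D$ of the spaces $W_gH^\infty$ is dense in $K^\infty$.

For $\theta\in I$ and small $\lambda$ we have $\rho(\alpha_\theta x_\lambda)W=W\alpha_\theta(x_\lambda)$. By dyadic decomposition, (13) gives Taylor expansions between smooth vectors. Compare coefficients and integrate over $\theta$. Doing the same for $W^*$, we obtain on smooth vectors
$$Y^\rho(v,f)W=WY(v,f),\qquad W^*Y^\rho(v,f)=Y(v,f)W^*\qquad(\operatorname{supp}f\subset I).\tag{15}$$

By (15) and the density of $\mathcal D$, the adjoint relations and the locality relations $(z_1-z_2)^N[Y(u,z_1),Y(v,z_2)]=0$ pass to $Y^\rho$ on $I$ and on $I\times I$, respectively. The sets $I\times I$ cover the torus, so these relations hold globally. By the continuity in Lemma 4, the identities
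$$Y(u_{(N-1-k)}v,z)=\tfrac1{k!}\,\partial_{z_1}^k\big[(z_1-z)^NY(u,z_1)Y(v,z)\big]_{z_1=z}\qquad(k\ge0)$$
pass to $Y^\rho$ in the same way. Thus $Y^\rho$ maps $V$ to mutually local fields and preserves the vacuum and all $n$-th products. So it defines a weak module [LL, Chapter 5].

Let $Z=\overline{Y(v,f)}$, so that $\rho_I(Z)=W_1ZW_1^*$. Since $W_1^*W_g\in\mathcal A(I)'$, equation (15) shows that $\rho_I(Z)$ agrees with $Y^\rho(v,f)$ on $\mathcal D$. This is a core for the latter, so $\overline{Y^\rho(v,f)}\subset\rho_I(Z)$.

Letting $W_g\to W_1$ in (15) shows that $\overline{Y^\rho(v,f)}$ is defined on $W_1H^\infty$, which is a core for $\rho_I(Z)$. This proves (2). With (F3) and a partition of unity, (2) gives $\nu_0^\rho=L$.

### Step 6. Rotation averages of even observables

For $0<s\le1$ let $\mathcal E_s=\{x\in\mathcal A(J_s):x=x^*=\tau x,\ \|x\|\le1\}$, and put
$$\mu(s)=\sup_\rho\ \sup_{x\in\mathcal E_s}\|M_0(\rho(x))-\omega(x)\|_L\le2 .$$
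The function $\mu$ is nondecreasing. We claim that
$$\mu(s)\le Cs^2.\tag{16}$$

Each $x\in\mathcal E_s$ equals $y_\lambda$ with $\lambda=\tan(s/2)$ and $y=\tau y\in\mathcal A(I_0)$. Since $y^{(1)}=0$, (13) gives
$$\|P_E(\rho(x)-\omega(x))P_E\|\le\min(2,\,Cs^2E^2).\tag{17}$$
In particular $\mu(s)\le Cs$.

Next, $\beta\mathcal E_s\subset\mathcal E_{s/2}$. To see this, compare the $\lambda^2$ terms of $\tau(y_\lambda)=y_{-\lambda}$ in (9), for $y$ with $y^{(2)}=\nu$. This gives $\Theta L_n\Theta=L_n$. So $\Theta$ commutes with $e^{iT(f)}$ for odd real $f$, and $\beta$ is implemented by such a unitary.

Let $s\le\frac12$, $x\in\mathcal E_s$, $m\ge1$ and $B=M_m(\rho(x))$. The commutator $[\alpha_{u/2}x,\alpha_{-u/2}x]$ is odd in $u$. So locality gives
$$[B,B^*]=M_0(\rho(x')),\qquad x'=\frac i{2\pi}\int_{-2s}^{2s}\sin(mu)\,[\alpha_{u/2}x,\alpha_{-u/2}x]\,du .$$
The element $x'\in\mathcal A(J_{2s})$ is self-adjoint, with $\|x'\|\le Cms^2$. It is $\tau$-invariant, because $\tau$ reverses products and $\tau\alpha_u=\alpha_{-u}\tau$. In the vacuum representation, the same commutator identity and (17) give
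$$\omega(x')=\|M_{-m}(x)\Omega\|^2\le C(sm)^4 .$$
Hence $\|[B,B^*]P_E\|\le Cm^4\big(s^2\mu(2s)+s^4\big)E$. Lemma 1 now yields
$$\|M_{\pm m}(\rho(x))\|_L\le Cm^3\big(s\,\mu(2s)^{1/2}+s^2\big).$$

By Lemma 5, $\|M_0(\rho(x-\beta x))\|_L\le C\big(s\,\mu(2s)^{1/2}+s^2\big)$. The vacuum case bounds $|\omega(x-\beta x)|$ by the same quantity. Therefore
$$\mu(s)\le\mu(s/2)+C\big(s\,\mu(2s)^{1/2}+s^2\big).$$
Sum this over $s,s/2,s/4,\dots$, using monotonicity and $\mu(0+)=0$. For $q(s)=\mu(s)/s^2$ we get $q(s)\le C\big(q(2s)^{1/2}+1\big)$. Since $q\le8$ on $[\frac12,1]$, induction over dyadic intervals shows that $q$ is bounded. This proves (16).

### Step 7. Sharpness

Let $D\ge2$ be even and $v\in V_D$. Choose $x=\tau x\in\mathcal A(I_0)$ with $x^{(D)}=v$, and put
$$\Psi(\lambda)=M_0(\Gamma_0(\lambda))-\omega(x)P_E .$$
This function is entire and bounded by $Ce^{\kappa E|\lambda|}$. Apply (16) to the real and imaginary parts of $x_\lambda\in\mathcal A(J_{2|\lambda|})$ when $|\lambda|\le\frac12$, and use (12). We obtain
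$$\|\Psi(\lambda)\|\le C(\lambda^2E+E^{-1})\qquad(-1\le\lambda\le1).$$

Apply (TC) to $E\Psi(\lambda)/(E\lambda+i)^2$ on the upper unit half-disc, and to $E\Psi(\lambda)/(E\lambda-i)^2$ on the lower one. This gives $\|\Psi(\lambda)\|\le C/E$ on $|\lambda|=1/E$. So the $D$-th coefficient of $\Psi$ has norm at most $CE^{D-1}$. By (12), it differs from $(Rv)_0^\rho P_E$ by $O(1)$.

Since $Rv-2^Dv\in V_{\le D-1}$, (14) now gives $\|w_0^\rho P_E\|\le C_wE^{D-1}$ for all $w\in V_{\le D}$. By Lemma 2(b), $Y^\rho$ is sharp. The vacuum case together with (F4) shows that $V$ is strongly local. ∎

## 4. Proof of Theorem B

The "only if" part follows from Theorem A. Assume now that $H$ is sharp, and let $K\ne0$ be any sharp representation.

### Step 1. A local net on $K$

This step follows [CTW]. The *generators in $I$* are the following operators, with all test functions supported in $I$:

* $T(f)$ and $Y(v,f)$, for $f$ real and $v\in V_1$ Hermitian;
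* $Y(v,g^{d-1})$, for $g\ge0$ and $v\in V_d$ Hermitian primary, $d\ge2$.

Their span contains $Y(v,f)$ for all primary $v$ of positive weight and all $f$ supported in $I$. Indeed, let $f$ be real, let $M>\|f\|_\infty$, and let $\chi\ge0$ be a cutoff in $I$ equal to $1$ on $\operatorname{supp}f$. Then $f=\chi^{d-1}(M+f)-M\chi^{d-1}$.

Let $Z=Y(v,g^{d-1})$ be a generator of the second kind. Conjugate the bound $\|v_0\xi\|\le C\|(1+L)^{d-1}\xi\|$ as in (3), with $f=g+\varepsilon$. For $\xi\in K^\infty$ this gives
$$\|Y(v,f^{d-1})\xi\|\le C\big\|\big(t(f)+r(f)+T(f)\big)^{d-1}\xi\big\|.$$
Letting $\varepsilon\to0$ along a subsequence, we get $\|Z\xi\|\le C\|(a+T(g))^{d-1}\xi\|$ for some real $a$.

The group $e^{isT(g)}$ preserves $K^\infty$ and commutes with $Z$ there. So $K^\infty$ is a core for the powers of $T(g)$. It follows that $\overline Z$ is reduced by each bounded spectral subspace of $T(g)$ and is bounded on it. Hence $\overline Z$ is self-adjoint. Generators of the first kind are essentially self-adjoint by (F2).

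Let $Z_1,Z_2$ be generators with disjoint supports. If $Z_1$ is of the first kind, differentiating $e^{isZ_1}Z_2e^{-isZ_1}$ on $K^\infty$ shows that they commute strongly.

If both are of the second kind, then $T(g_1)$ and $T(g_2)$ commute strongly with each other and with $Z_1,Z_2$. The invariant domain $K^\infty$ is a joint core for their powers. So the relation $\langle Z_1\eta,Z_2\xi\rangle=\langle Z_2\eta,Z_1\xi\rangle$ extends to their joint bounded spectral subspaces, on which $Z_1,Z_2$ are bounded. Again $Z_1$ and $Z_2$ commute strongly.

We now identify generators with their closures. They generate a local net $\mathcal B(I)$ on $K$, which satisfies the hypotheses of Lemma 5.

Take $K=H$ and $y\in\mathcal B(I)'$. Smearing $y$ over small rotations gives operators that preserve $H^\infty$ and commute with any prescribed finite set of generators in $I$. Passing to the strong limit, $y$ commutes with $\overline{Y(v,f)}$ for all primary $v$ and all $f$ supported in $I$.

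By [CKLW, Theorem 8.1], if a generating set of quasi-primary fields of an energy-bounded $V$ generates a local net, then $V$ is strongly local and this is its net. So $V$ has a net $\mathcal A$, generated by the generators on $H$. By (F4) its VOA is $V$.

### Step 2. The scaling limit exists in norm

Let $x\in\mathcal B(J_s)$, with $\|x\|\le1$ and $s\le\frac12$. Locality gives $\|[M_m(x),M_m(x)^*]\|\le Cs$. By Lemma 1, applied to $x$ and to $x^*$,
$$\|M_m(x)P_E\|\le C(sE)^{1/2}\qquad(m\ne0).$$
Lemma 5 then gives $\|M_0(x-\beta x)\|_L\le Cs^{1/2}$.

For a unit vector $\xi\in P_EK$ and local $y$ we have $\langle\xi,y\xi\rangle=\sum_{|m|\le E}\langle\xi,M_m(y)\xi\rangle$. Therefore
$$|\langle\xi,(x-\beta x)\xi\rangle|\le C_\xi\,s^{1/2}.$$
Put $J=J_{1/2}$. The normal states $\langle\xi,\beta^j(\cdot)\xi\rangle$ on $\mathcal B(J)$ thus form a Cauchy sequence in norm. Their limit $\sigma_\xi$ is a **normal** state.

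### Step 3. Its moments

Let $p$ be a noncommutative polynomial in symbols for the generators in $J$, and let $p^K$ be its value on $K^\infty$. We claim that $\lim_j\langle\xi,\beta^j(p^K)\xi\rangle$ exists, and depends neither on the sharp representation $K$ nor on the unit vector $\xi\in K^\infty$.

Put $\varepsilon=2^{-j}$. The map $\beta^j$ replaces the test function $f$ of a generator of weight $d$ by $\varepsilon^{d-1}f(\cdot/\varepsilon)$. For $T(f)$ it also adds the scalar $\frac c{24}(1-\varepsilon^2)\hat f_0$. In the notation of Lemma 4, it therefore suffices to consider the distributions
$$\varepsilon^{\sum d_i}\prod_iz_i^{d_i}\ \langle\xi,X(z)\xi\rangle\prod_{i<l}(z_i-z_l)^{-N},\qquad z_i=e^{i\varepsilon\theta_i}.$$
Boundary values are taken from $|z_1|>\dots>|z_n|$.

Let $m=N\binom n2-\sum d_i$. The part of degree $k$ of the $V$-valued series inside (6) has coefficients in $V_{k-m}$. It vanishes for $k<m$, and for $k=m$ it is a scalar polynomial times $\Omega$. By Taylor's formula, $\varepsilon^{-m}\langle\xi,X(z)\xi\rangle$ converges in $C^\infty(J^n)$ to a polynomial that does not depend on $K$ or $\xi$. (The limit is zero if $m<0$.)

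The remaining factor is the fixed distribution $\prod_{i<l}\big(\sqrt{-1}\,(\theta_i-\theta_l)+0\big)^{-N}$ times a smooth function tending to $1$. This proves the claim.

Choose $\gamma$ with $\gamma(\theta)=2\arctan(\theta/2)$ on $J_1$, and put $\Omega'=U(\gamma)^*\Omega\in H^\infty$. On $J_1$, the map $\gamma$ conjugates $\theta\mapsto\theta/2$ to $\delta_{1/2}$. So expectations in $\Omega'$ are $\beta$-invariant. The claim, applied also to $(H,\Omega')$, gives
$$\langle\xi_j,p^K\xi_j\rangle\longrightarrow\langle\Omega',p^H\Omega'\rangle.\tag{18}$$
Here $\xi_j=U_\beta^{-j}\xi$, where $U_\beta$ is a diffeomorphism unitary implementing $\beta$.

### Step 4. The moments determine the state

The vectors $p^H\Omega'$ are dense in $H^\infty$. This follows from the Reeh–Schlieder theorem for fields and Lemma 3, applied in the interval $\gamma J$ and transported by $U(\gamma)^*$.

For $\eta_j\in K$ and $\eta\in H$, write $\eta_j\rightsquigarrow\eta$ if
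$$\inf_p\Big(\|\eta-p^H\Omega'\|+\limsup_j\|\eta_j-p^K\xi_j\|\Big)=0 .$$
By (18), this implies $\langle\xi_j,\eta_j\rangle\to\langle\Omega',\eta\rangle$. It also implies $\|\eta_j-p^K\xi_j\|\to\|\eta-p^H\Omega'\|$ for every $p$.

Suppose $\eta_j\rightsquigarrow\eta$, and let $Z$ be a generator in $J$. Since $Z^H$ is essentially self-adjoint on $H^\infty$, we can choose $p$ with $\|\eta-(Z^H\pm i)p^H\Omega'\|$ arbitrarily small. The resolvents are contractions, so
$$(Z^K\pm i)^{-1}\eta_j\rightsquigarrow(Z^H\pm i)^{-1}\eta .$$
Start from $\xi_j\rightsquigarrow\Omega'$ and iterate. For every polynomial $x$ in such resolvents and every unit vector $\xi\in K^b$, we obtain
$$\sigma_\xi(x^K)=\langle\Omega',x^H\Omega'\rangle .$$

The vector $\Omega'$ is cyclic for $\mathcal A(J)$. So the GNS representation of the normal state $\sigma_\xi$ is a normal surjective homomorphism $\pi_J:\mathcal B(J)\to\mathcal A(J)$ with $\pi_J(x^K)=x^H$. It does not depend on $\xi$. By covariance we get such a map $\pi_I$ for every interval $I$. These maps are compatible, since they are determined on generators.

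### Step 5. Injectivity

Write $\ker\pi_I=e_I\mathcal B(I)$, with $e_I$ a central projection. The family $e_I$ is covariant and increases with $I$.

We use an argument of Borchers. Let $U(a)$ be the Möbius translation group fixing one endpoint of $I$, oriented so that it shrinks $I$ for $a\ge0$. For $\zeta\in e_IK$ and $\eta\perp e_IK$, the function $\langle\eta,U(a)\zeta\rangle$ vanishes for $a\ge0$. The generator is semibounded, so this function extends analytically to a half-plane and vanishes identically. Thus $e_I$ does not change when the other endpoint moves. Hence $e_I$ is independent of $I$.

In particular $\beta(e_J)=e_J$. For every unit vector $\xi\in K^b$ it follows that
$$\langle\xi,e_J\xi\rangle=\sigma_\xi(e_J)=\langle\Omega',\pi_J(e_J)\Omega'\rangle=0 .$$
So every $\pi_I$ is an isomorphism, and $\rho_I=\pi_I^{-1}$ is a DHR representation.

### Step 6. The categories

By (2), $Y^\rho$ and the given representation have the same closed generators. Write $1=f_1+f_2$, with each $f_i$ real and supported in an interval. The symmetric operator $\overline{T(f_1)}+\overline{T(f_2)}$ agrees with each of the two Hamiltonians on a core for that Hamiltonian. So the Hamiltonians coincide. The two module structures then agree on a generating set of $V$, and hence on $V$. Thus $\rho\mapsto Y^\rho$ is surjective.

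By (2), a bounded intertwiner of DHR representations intertwines the closed localized fields. Using $1=f_1+f_2$, it intertwines the Hamiltonians, and then all modes. Conversely, an intertwiner of the Hamiltonians and the modes intertwines the self-adjoint generators. It therefore intertwines their resolvents, and hence the DHR representations. Applied to the identity operator, this also shows that $\rho\mapsto Y^\rho$ is injective. ∎

By Step 1 and (2), every generator $Z$ in $I$ satisfies $e^{iZ^\rho}=\rho_I(e^{iZ})$. This extends the group-level identity of [AGT] to the one-parameter groups generated by primary fields of any weight.

## 5. Proof of Theorem C

Let $K$ be a positive-energy representation. By (F1), $V$ is strongly generated by a finite set $\mathcal F$ of Hermitian quasi-primary vectors, of weights between $1$ and some $d_*$. Thus, for $D\ge1$, the space $V_D$ is spanned by vectors $w=a_{(-1)}b$, where $a=L_{-1}^ju$, $u\in\mathcal F$, and $\operatorname{wt}a+\operatorname{wt}b=D$.

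In the formula for this normally ordered product, reorder the finitely many terms containing $a_n$ with $-\operatorname{wt}a<n<0$. The commutator formula gives
$$w_k=\sum_{n<0}a_nb_{k-n}+\sum_{n\ge0}b_{k-n}a_n+w'_k,\tag{19}$$
where $w'\in V_{\le D-1}$ does not depend on $k$. Between vectors of energy at most $E$, all intermediate vectors in (19) have energy at most $E$.

Define the seminorm
$$\|v\|_E=\Big\|\sum_{n\ge0}(v_n)^*v_nP_E\Big\|^{1/2}.$$
Only $n\le E$ contribute, so it is finite. Let $\Lambda=\Lambda(E)$ be the least number $\Lambda\ge E$ such that
$$\|u\|_E\le\Lambda^{\operatorname{wt}u}E^{-1/2}\qquad(u\in\mathcal F).\tag{20}$$
Either $\Lambda=E$, or equality holds in (20) for some $u$. For $a$ as above, (F1) shows that $\|a\|_E$ and $\|a^*\|_E$ are at most $C\Lambda^{\operatorname{wt}a}E^{-1/2}$.

### Step 1. Bounds for all fields in terms of $\Lambda$

For $w\in V_{\le D}$ and unit vectors $\xi,\eta\in P_EK$, we claim
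$$\|P_EY(w,1)P_E\|\le C\Lambda^D,\tag{21}$$
$$\sum_k|\langle\eta,w_k\xi\rangle|^2\le C\Lambda^{2D}/E\qquad(D\ge1).\tag{22}$$

Put $w(\theta)=\sum e^{-ik\theta}w_k$, and let
$$A(\theta)=\sum_{n\ge0}e^{-in\theta}a_n,\qquad\tilde A(\theta)=\sum_{n>0}e^{-in\theta}(a^*)_n .$$
For $w=a_{(-1)}b$, formula (19) reads
$$\langle\eta,w(\theta)\xi\rangle=\langle\tilde A(\theta)\eta,b(\theta)\xi\rangle+\langle\eta,b(\theta)A(\theta)\xi\rangle+\langle\eta,w'(\theta)\xi\rangle .$$
The function $A(\theta)\xi$ takes values in $P_EK$. Its $L^2$ norm is at most $\|a\|_E$, and its supremum norm is at most $(E+1)^{1/2}\|a\|_E$. The same holds for $\tilde A(\theta)\eta$, with $a^*$ in place of $a$.

Taking supremum norms proves (21) by induction on $D$. Taking $L^2$ norms then proves (22). Terms of lower weight are covered by (21), since $\Lambda^{D-1}\le\Lambda^D/E$.

### Step 2. Positive modes

For every Hermitian quasi-primary $u\in V_d$, $d\ge1$, we claim
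$$\Big\|\sum_{n\ge1}u_{-n}u_nP_E\Big\|\le CE\Lambda^{2d-2}.\tag{23}$$
For $d=1$ this is the Sugawara inequality $\sum_{n\ge1}u_{-n}u_n\le\|u\|^2L$, which follows from positivity of the coset Hamiltonian.

Let $d\ge2$. Consider a dyadic block $m\le n,n'<2m$ with $m\le E$, and a term $w=w^\iota$ of (5), of weight $D$. The norm of the Toeplitz matrix $(P_Ew_{n-n'}P_E)$ is at most
$$\sup_\theta\Big\|\sum_{|k|<m}e^{ik\theta}P_Ew_kP_E\Big\|.$$
If $D\ge1$, this is at most $C(m/E)^{1/2}\Lambda^D$, by (22) and Cauchy–Schwarz. If $D=0$, it is a constant.

Each monomial of $q_\iota$ multiplies the matrix on the left and right by diagonal matrices, at a total cost $Cm^{2d-1-D}$. Recall that $D\le2d-2$, $d\ge2$ and $m\le E\le\Lambda$. So the matrix $(P_E[u_n,u_{-n'}]P_E)$ has norm at most $Cm(m/E)^{1/2}\Lambda^{2d-2}$.

By Lemma 1, the block contributes at most $C(mE)^{1/2}\Lambda^{2d-2}$. Summing over dyadic $m\le E$ proves (23).

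### Step 3. A polynomial bound

Let $u\in\mathcal F$ have weight $d$. Lemma 1, (5) and (21) give
$$\|u_1P_{E+1}\|^2\le(E+1)\|[u_1,u_{-1}]P_E\|\le CE\Lambda(E)^{2d-2}.$$
Since $u_0=-d^{-1}[L_{-1},u_1]$, we get $\|u_0P_E\|\le CE^{3/2}\Lambda^{d-1}$. With (23) this gives $\|u\|_E\le CE^{3/2}\Lambda^{d-1}$.

Minimality in (20) now yields $\Lambda(E)\le CE^2$. By (21), $K$ is energy-bounded, so Lemma 2 applies.

### Step 4. A linear bound

Suppose that $\Lambda(E)\le AE^{1+s}$ for all $E$, where $A\ge1$ and $0\le s\le1$. By (21) and Lemma 2(a), each $u\in\mathcal F$ of weight $d$ satisfies
$$\|u_0P_E\|\le CE^{1/2}(AE^{1+s})^{d-1}.$$
By (23), the same bound holds for $\|u\|_E$. Minimality in (20) gives
$$\Lambda(E)\le CA^\vartheta E^{1+\vartheta s},\qquad\vartheta=1-1/d_*,$$
with $C\ge1$ independent of $A$ and $s$.

Iterate, starting from Step 3. The exponents $s$ tend to $0$ and the constants $A$ stay bounded. Hence $\Lambda(E)\le CE$.

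### Step 5. Zero modes

Now (22), (23) and (F1) give $\|w\|_E\le CE^{D-1/2}$ for all $w\in V_{\le D}$, $D\ge1$.

Let $w=a_{(-1)}b\in V_D$. If $\operatorname{wt}b\ge1$, then (19), Cauchy–Schwarz and (21) give
$$\|w_0P_E\|\le\|a^*\|_E\|b\|_E+\|b^*\|_E\|a\|_E+\|w_0'P_E\|\le CE^{D-1}.$$
If $b=\Omega$ and $j\ge1$, then $w_0$ is a multiple of $u_0$ with $\operatorname{wt}u<D$, and (21) gives the same bound. Therefore
$$\|w_0P_E\|\le C\Big(E^{D-1}+\sum_{u\in\mathcal F\cap V_D}\|u_0P_E\|\Big)\qquad(w\in V_{\le D}).\tag{24}$$

Suppose that $\|u_0P_E\|\le AE^{\operatorname{wt}u-1+s}$ for all $u\in\mathcal F$ of weight at least $2$, where $A\ge1$ and $0\le s\le\frac12$. We know this for $s=\frac12$. For such a $u$ of weight $d$, apply (24) with $D=2d-2\ge2$, and then Lemma 2(a). This replaces $(A,s)$ by $(CA^{1/2},s/2)$, with $C$ independent of $A$ and $s$. Iterating gives the bound with $s=0$.

By (24) and Lemma 2(b), $K$ is sharp. The remaining assertions follow from Theorem B. ∎
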